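\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\inner}[1]{\langle #1 \rangle}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\detr}{\operatorname{det}^{r}}

\begin{document}

\title[Determinants over Hyperbolic Groups]{Continuity of Fuglede--Kadison Determinants over Hyperbolic Groups}
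\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\textbf{Abstract}}
We prove that the regular Fuglede--Kadison determinant is continuous on the square matrices of fixed finite support over the group ring of any word hyperbolic group. This answers a question of L\"uck for hyperbolic groups, their products with $\zz^n$, and all subgroups of these.

Continuity follows from a power bound on spectral density functions near zero which holds uniformly on a neighbourhood of any given matrix. The bound needs no spectral gap, and it remains valid for matrices with exponentially decaying coefficients.

\tableofcontents
\newpage

\section{Introduction}

The Fuglede--Kadison determinant, \cite{FK}, underlies both $L^2$-torsion, \cite{L1}, and the Brown measure, \cite{Br}. It is norm continuous on invertible operators. On all operators the regular determinant is upper semicontinuous, \cite[Lemma 3.1]{Liu}, but not continuous: a little spectral mass, placed extremely close to zero, can change it by any factor.

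L\"uck asked whether continuity is restored on the matrices over a group ring $\cc[G]$ whose entries are supported in a fixed finite set, \cite[Question 9.11(1)]{L2}; see also \cite[Question 6.7]{L3} and \cite[Section 12]{KKL}. The answer is negative for some groups with finite subgroups of unbounded order, \cite[Remark 9.12]{L2}. The positive answers that we know of in the literature are for abelian groups, where the determinant is a Mahler measure, \cite{Boyd}, and for virtually abelian groups, \cite{DFL}. Liu proved continuity along the particular families which define the $L^2$-Alexander torsion of a $3$-manifold, \cite{Liu}.

In this paper we answer the question affirmatively for every word hyperbolic group. The groups covered include the cocompact lattices in $\mathrm{Sp}(n,1)$, which have property (T), and the non-sofic hyperbolic groups of \cite{LM}. We make no claim about arbitrary groups of bounded torsion.

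The main theorem concerns the spectral density function $F_b$ of a matrix $b$. Given a matrix $a$, we find $C,\alpha>0$ such that
\[
F_b(\varepsilon)\leq F_a(0)+C\varepsilon^\alpha\qquad\textrm{for all }\varepsilon\geq0\textrm{ and all $b$ near $a$.}
\]
The matrices may be rectangular, and their coefficients need only satisfy a common exponential bound. For $b=a$ the inequality expresses positivity of the Novikov--Shubin invariant, which holds for free groups by \cite{Sau} and fails for some torsion-free solvable groups, \cite{KV}. It is the uniformity in $b$ that controls the determinant.

The closest earlier work is the proof by Bunina, Miasnikov and Muliarchyk of the strong Atiyah conjecture for torsion-free subgroups of hyperbolic groups, \cite{BMM}. They use a variational principle to choose good equations for a given kernel, and then count geodesic cuts to prove rapid decay of a projection. Lemmas \ref{commutator}, \ref{variational}, \ref{rapid}, \ref{counting} and \ref{cuts} below are adaptations of their arguments. We give the proofs because we apply them to the limit of a sequence of approximate kernels, and this limit is not determined by a subspace of $\ell^2(G)^k$. Lemma \ref{cutting} compresses a commutator between a kernel and a cokernel, an idea used for free variables in \cite{CS,MSW}. The new steps are the construction of the limit, a division theorem with exponential decay, and the vanishing theorem of Section \ref{null}.

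Section \ref{operators} fixes notation and contains the commutator estimates. In Section \ref{degenerations} we study a sequence of matrices which violates every power bound. We attach to it a module of exponentially decaying vectors, and construct an operator $T$ whose columns generate this module.

In Section \ref{null} we show that the excess spectral mass produces a non-zero solution of $T\xi=0$ of slow growth, which can be cut into pieces that are again solutions. We then prove that such a solution must vanish.

Section \ref{determinants} deduces the main theorem, and gives the applications to determinants, Brown measures and twisted $L^2$-torsion. The facts from hyperbolic geometry which we use are collected in the Appendix.

\section{Equivariant Operators and Commutators}\label{operators}

From now on $G$ is a word hyperbolic group with a fixed word length $|\cdot|$. We write $\dist(x,y)=|x^{-1}y|$, and $(x|y)$ for the Gromov product at the identity. The sphere of radius $n$ is $S_n$, and its indicator function is $\chi_n$. A bounded function on $G$ is identified with the corresponding multiplication operator. The letter $C$ denotes a constant which may change from line to line.

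Let $H$ be a separable Hilbert space. For $\xi:G\to H$ and $t\in\rr$ put
\[
\|\xi\|_t^2=\sum_{x\in G}e^{2t|x|}\|\xi(x)\|^2,\qquad [\xi]_n=\|\chi_n\xi\|_0 .
\]
The norm $\|\cdot\|_t$ defines the Hilbert space $\ell^2_t(G,H)$, and we omit the subscript when $t=0$. If $\dim H<\infty$ and $t'<t$, the inclusion of $\ell^2_t$ in $\ell^2_{t'}$ is compact. For $c>0$ we use the smoothed sequence
\[
[\xi]^c_n=\sum_{j\geq0}e^{-c|j-n|}[\xi]_j .
\]
The translations are $(\lambda_x\xi)(z)=\xi(x^{-1}z)$. For a function $f$ we put $f^x(z)=f(x^{-1}z)$, so that $\lambda_xf=f^x\lambda_x$ as operators.

An operator $B:\ell^2(G,H)\to\ell^2(G,H')$ is \emph{equivariant} if it commutes with the translations. Matrices over $\cc[G]$, acting by right multiplication, are examples. Let $\delta_j$ be the vectors of an orthonormal basis of $H$, placed at the identity. We call the vectors $B\delta_j$ the \emph{columns} of $B$, and set
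\[
|B|_t^2=\sum_j\|B\delta_j\|_t^2,\qquad [B]_n^2=\sum_j[B\delta_j]_n^2 .
\]
Then $|B^*|_t=|B|_t$. The von Neumann trace is $\tau(A)=\sum_j\inner{\delta_j,A\delta_j}$. Thus $|B|_0^2=\tau(B^*B)$, and $|AB|_0$ is at most $\|A\|\,|B|_0$ and at most $|A|_0\|B\|$. The \emph{support projection} of $B$ is the projection onto $(\ker B)^\perp$, and its trace is the \emph{rank} of $B$.

Suppose that the blocks of a matrix $Y$, equivariant or not, satisfy $\|Y(x,y)\|\leq\beta(x^{-1}y)$. The Haagerup inequality, Theorem \ref{haagerup}, gives
\begin{equation}\label{rd}
\|Y\|\leq C\sum_n(1+n)[\beta]_n,\qquad \|Y\chi_m\|+\|\chi_mY\|\leq C(1+m)\|\beta\| .
\end{equation}
Consequently, for $t>0$, any vectors $u^j$ with $\sum_j\|u^j\|_t^2<\infty$ are the columns of an equivariant operator $B$. For $|r|<t$ this operator is bounded on $\ell^2_r$, with norm at most $C|B|_t$. It follows also that the sets
\[
\BB(t,M)=\{\,b:\ell^2(G,\cc^l)\to\ell^2(G,\cc^k)\textrm{ equivariant}\ :\ |b|_t\leq M\,\}
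\]
are compact in operator norm, and that norm convergence in them is the same as convergence of each coefficient.

\begin{lemma}\label{growth}
An equivariant projection $p$ on $\ell^2(G,\cc^k)$ satisfies $[p]_n\leq C(1+n)\tau(p)$.
\end{lemma}
\begin{proof}
Let $B$ be obtained from $p$ by keeping the blocks with $\dist(x,y)=n$. By \eqref{rd}, $[p]_n^2=\tau(B^*p)\leq\|B\|\tau(p)\leq C(1+n)[p]_n\tau(p)$.
\end{proof}

There are $\kappa>0$ and a totally bounded metric $\sigma$ on $G$ such that
\[
\tfrac12e^{-\kappa(x|y)}\leq\sigma(x,y)\leq e^{-\kappa(x|y)}\qquad\textrm{for }x\neq y,
\]
see \cite[proof of Lemma 3.2]{BMM}. Two subsets of $G$ are \emph{separated} if their $\sigma$-distance is positive. We let $\Lip$ be the algebra of functions on $G$ for which
\[
\|f\|_{\Lip}=\sup_x|f(x)|+\sup_{x,y}e^{\kappa(x|y)}|f(x)-f(y)|
\]
is finite. It is translation invariant and contains the finitely supported functions.

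Choose a finite $\frac1{16}$-net $\{z_\nu\}$ for $\sigma$, and put
\[
E_\nu=\{x:\sigma(x,z_\nu)\geq\tfrac38\},\qquad E'_\nu=\{x:\sigma(x,z_\nu)\leq\tfrac1{16}\}.
\]
Choose $f_\nu\in\Lip$ with values in $[0,1]$, equal to $1$ where $\sigma(\cdot,z_\nu)\leq\frac18$ and to $0$ where $\sigma(\cdot,z_\nu)\geq\frac14$. Then $E_\nu$ is separated from $\supp f_\nu$, and $E_\nu'$ is separated from $\supp(1-f_\nu)$. This finite family is fixed for the rest of the paper.

\begin{lemma}\label{commutator}
Let $0<2t\leq\kappa$, let $B$ be equivariant with $|B|_t<\infty$, let $f\in\Lip$, and let $\xi\in\ell^2_{-t/2}$.
\begin{enumerate}
\item We have
\[
\|[B,f]\xi\|_t\leq C|B|_t\|f\|_{\Lip}\sum_m(1+m)e^{-tm}[\xi]_m .
\]
\item If $E$ is separated from $\supp f$ then, with $C$ depending on $t$, $E$ and $f$,
\[
\Big(\sum_{x\in E\cap S_n}\|[B,f]\lambda_x\xi\|_t^2\Big)^{1/2}\leq C|B|_t\,[\xi]^{t/2}_n .
\]
\end{enumerate}
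\end{lemma}
\begin{proof}
Let $Y$ be the matrix with blocks $Y(w,z)=e^{t|w|}(f(z)-f(w))B(w,z)$. Put $\beta(g)=e^{t|g|}\|B(1,g)\|_{\HS}$, so that $\|\beta\|=|B|_t$. Since $2t\leq\kappa$ and $|w|-2(w|z)=\dist(w,z)-|z|$, we have
\begin{equation}\label{block}
\|Y(w,z)\|_{\HS}\leq\|f\|_{\Lip}\,e^{-t|z|}\beta(w^{-1}z).
\end{equation}
By \eqref{rd}, $\|Y\chi_m\|\leq C(1+m)e^{-tm}|B|_t\|f\|_{\Lip}$, which proves (1).

For (2), let $X$ be the matrix whose columns are the vectors $\lambda_x\xi$ with $x\in E\cap S_n$. We must estimate $\|YX\|_{\HS}$. The entries of $\chi_mX$ only involve values of $\xi$ on the spheres $S_j$ with $|j-n|\leq m$. Put $\theta_m=\sum_{|j-n|\leq m}[\xi]_j$. Split $G$ into a set $Z_0$ separated from $\supp f$ and a complementary set $Z_1$ separated from $E$.

By Lemma \ref{counting},
\begin{equation}\label{far}
\|\chi_{Z_1}\chi_mX\|_{\HS}\leq C\theta_m ,
\end{equation}
and we pair this with the bound on $\|Y\chi_m\|$. If $z\in Z_0$ then $Y(w,z)$ vanishes unless $w\in\supp f$. So Lemma \ref{counting} and \eqref{block} give $\|Y\chi_{Z_0}\chi_m\|_{\HS}\leq Ce^{-tm}|B|_t$, and we pair this with the bound $\|\chi_mX\|\leq C(1+m)\theta_m$ from \eqref{rd}. Altogether
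\[
\|YX\|_{\HS}\leq C|B|_t\sum_m(1+m)e^{-tm}\theta_m\leq C|B|_t\,[\xi]_n^{t/2}. \qedhere
\]
\end{proof}

\section{Degenerations}\label{degenerations}

\subsection{Basic Definitions and Properties}

Fix $t$ with $0<2t\leq\kappa$, and a free ultrafilter $\omega$ on $\nn$. Limits in the index $i$ are taken along $\omega$, and ``almost all $i$'' refers to $\omega$. Given numbers $m_i\in(0,1]$ tending to zero, we call a sequence $(\varepsilon_i)$ \emph{negligible} if, for each $N$, we have $|\varepsilon_i|\leq m_i^N$ for almost all $i$.

\begin{definition}\label{degeneration}
A \emph{degeneration} consists of operators $b_i\in\BB(t,M)$ converging to an operator $a$ of rank $d$, numbers $m_i\in(0,1]$ tending to zero, and equivariant projections $q_i$ on $\ell^2(G,\cc^k)$ such that
\begin{enumerate}
\item $\tau(q_i)=k-d+m_i$,
\item the sequence $|q_ib_i|_0$ is negligible.
\end{enumerate}
\end{definition}

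Thus $b_i$ has an approximate cokernel which exceeds the cokernel of $a$ by $m_i$, with an error smaller than every power of $m_i$. We will prove in Theorem \ref{nodegeneration} that this cannot happen. Until then a degeneration is fixed.

Let $\HH$ be the Hilbert space ultrapower of $\ell^2_t(G,\cc^k)$. Its elements are the classes $\bu$ of bounded sequences $(u_i)$, with $\|\bu\|=\lim\|u_i\|_t$. Such a sequence converges in $\ell^2_{t/2}$ to a vector $\iota\bu$, and $\iota:\HH\to\ell^2_t(G,\cc^k)$ is a contraction.

\begin{definition}
A representative $(u_i)$ of $\bu\in\HH$ is \emph{good} if $\|q_iu_i\|$ is negligible. We write $\RR\subseteq\HH$ for the subspace of classes having a good representative.

A sequence of equivariant operators $B_i:\ell^2(G,H)\to\ell^2(G,\cc^k)$ is \emph{admissible} if $|B_i|_t$ is bounded, $|q_iB_i|_0$ is negligible, and $B_i$ converges for the norm $|\cdot|_{t/2}$.
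\end{definition}

The space $\RR$ is translation invariant, and $\iota\RR$ contains the columns of $a$. Adjoining a good representative to an admissible sequence, as an extra column, gives an admissible sequence.

\begin{lemma}\label{lifting}
The subspace $\RR$ is closed. If $\bu^j\in\RR$ satisfy $\sum_j\|\bu^j\|^2\leq1$, then the operator with columns $\iota\bu^j$ is the limit of an admissible sequence.
\end{lemma}
\begin{proof}
Let $(u_i)$ represent an element of the closure of $\RR$. For each $n$ there is a good representative $(u^n_i)$ such that
\[
I_n=\{i\geq n:\|u_i^n-u_i\|_t\leq1/n,\ \|q_iu^n_i\|\leq m_i^n\}
\]
belongs to $\omega$. For $i\in I_1$ let $n(i)$ be the largest $n$ with $i\in I_n$. Then $n(i)\to\infty$, so $(u_i^{n(i)})$ is a good representative of the given class.

For the second statement choose good representatives with $\|u_i^j\|_t\leq2\|\bu^j\|$ for all $i$ and $j$. Now let $n(i)$ be the largest $n\leq i$ with $\sum_{j\leq n}\|q_iu_i^j\|^2\leq m_i^n$. Again $n(i)\to\infty$. Let $B_i$ have columns $u_i^j$ for $j\leq n(i)$, and zero for $j>n(i)$. Each column converges in $\ell^2_{t/2}$ and the tails in $j$ are uniformly small, so $(B_i)$ is admissible.
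\end{proof}

\begin{lemma}\label{smallrank}
Let $B_i:\ell^2(G,H)\to\ell^2(G,\cc^k)$ be bounded equivariant operators such that $|q_iB_i|_0$ is negligible. There are equivariant projections $p_i$, each dominated by the support projection of $B_i$, such that
\[
\tau(p_i)\leq d-m_i/2\quad\textrm{and}\quad\|B_i(1-p_i)\|\textrm{ is negligible.}
\]
\end{lemma}
\begin{proof}
The sequence $\varepsilon_i=2|q_iB_i|_0^2/m_i$ is negligible. Let $p_i$ and $\tilde p_i$ be the spectral projections of $B_i^*B_i$ and $B_iB_i^*$ for the interval $(\varepsilon_i,\infty)$. They have the same trace, and $\|B_i(1-p_i)\|^2\leq\varepsilon_i$.

If $\varepsilon_i>0$, the inequality $\varepsilon_i\tilde p_i\leq B_iB_i^*$ gives $\tau(q_i\tilde p_i)\leq m_i/2$. If $\varepsilon_i=0$ then $q_i\tilde p_i=0$. In both cases $\tau(\tilde p_i)\leq\tau(1-q_i)+m_i/2=d-m_i/2$.
\end{proof}

The next lemma is our source of elements of $\RR$. They are obtained by cutting an approximate solution with a Lipschitz function.

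\begin{lemma}\label{cutting}
Let $(B_i)$ be admissible and let $f\in\Lip$. Suppose that $\xi_i\in\ell^2(G,H)$ converge to $\xi$ in $\ell^2_{-t/2}$, that $\|\xi_i\|\leq C/m_i$, and that $\|B_i\xi_i\|$ is negligible. Then the class of $([B_i,f]\xi)$ lies in $\RR$.
\end{lemma}
\begin{proof}
By Lemma \ref{commutator}(1) this class is also represented by $u_i=[B_i,f]\xi_i$. Let $U_i$ be the equivariant operator with the single column $u_i$. Then $\|U_i\|\leq C$ for almost all $i$, and so $\|B_i^*q_iu_i\|=|B_i^*q_iU_i|_0\leq C|q_iB_i|_0$. Hence
\[
\|q_iu_i\|^2=\inner{B_if\xi_i,q_iu_i}-\inner{fB_i\xi_i,q_iu_i}\leq C\|\xi_i\|\,|q_iB_i|_0+C\|B_i\xi_i\|,
\]
which is negligible.
\end{proof}

\begin{corollary}\label{syzygy}
Let $(B_i)$ be admissible, and suppose that its limit $B$ has rank at least $d$. Then $B$ has rank exactly $d$. For every $\eta\in\ell^2(G,H)$ with $B\eta=0$ and every $f\in\Lip$, the class of $([B_i,f]\eta)$ lies in $\RR$.
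\end{corollary}
\begin{proof}
Let $Q$ be the support projection of $B$, and take $p_i$ from Lemma \ref{smallrank}. Since $\|(1-p_i)B^*\|\to0$, we have $p_iQ\to Q$ strongly. Therefore
\[
d\leq\tau(Q)\leq\lim|p_iQ|_0^2,\qquad |p_iQ|_0^2+|p_i(1-Q)|_0^2=\tau(p_i)\leq d .
\]
So $\tau(Q)=d$ and $|p_i(1-Q)|_0\to0$. By equivariance, $p_i(1-Q)\to0$ strongly. Thus $\xi_i=(1-p_i)\eta$ converges to $\eta$, and Lemma \ref{cutting} applies.
\end{proof}

\subsection{Construction of a Generating Operator}

We now select generators for $\iota\RR$ by maximising a determinant. This is the variational principle of \cite[Propositions 4.2 and 4.3]{BMM}, applied to $\RR$.

\begin{lemma}\label{variational}
There are $\bu^j\in\RR$, $j\in\nn$, with $\sum_j\|\bu^j\|^2\leq1$, such that the operator
\[
T:\ell^2(G,\ell^2(\nn))\to\ell^2(G,\cc^k)
\]
with columns $\iota\bu^j$ has the following property. For every $\bu\in\RR$ the equation $Tv=\iota\bu$ has a solution with $\|v\|^2\leq k\|\bu\|^2$.
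\end{lemma}
\begin{proof}
The positive operators $\rho$ on $\RR$ of trace at most one form a weak$^*$ compact convex set. Write $\rho=\sum_j|\bu^j\rangle\langle\bu^j|$, let $T_\rho$ have the columns $u^j=\iota\bu^j$, and put $A_\rho=T_\rho T_\rho^*$. Its blocks are
\[
A_\rho(y,z)=\sum_{x\in G}\sum_j u^j(x^{-1}y)\,u^j(x^{-1}z)^* .
\]
The inner sum is an affine weak$^*$ continuous function of $\rho$. The outer sum converges uniformly in $\rho$, because $\sum_j\|u^j\|_t^2\leq1$. Moreover $|A_\rho|_{t/2}\leq C$, since $T_\rho$ is uniformly bounded on $\ell^2_{t/2}$. It follows that the operators $A_\rho$ form a norm compact convex set $\mathcal A$.

For $\varepsilon>0$ let $A^\varepsilon$ maximise $\tau(\log(\,\cdot\,+\varepsilon))$ on $\mathcal A$. Differentiating along the segment from $A^\varepsilon$ to any $A'\in\mathcal A$ gives
\[
\tau\big((A^\varepsilon+\varepsilon)^{-1}A'\big)\leq\tau\big((A^\varepsilon+\varepsilon)^{-1}A^\varepsilon\big)\leq k .
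\]
The left hand side only decreases if $A^\varepsilon+\varepsilon$ is replaced by $A^\varepsilon+\varepsilon'$ with $\varepsilon'\geq\varepsilon$. Hence a limit point $A=TT^*\in\mathcal A$ of the $A^\varepsilon$, as $\varepsilon\to0$, satisfies $\tau((A+\varepsilon)^{-1}A')\leq k$ for all $A'\in\mathcal A$ and $\varepsilon>0$.

Let $u=\iota\bu$ with $\|\bu\|=1$, and take for $A'$ the operator given by $\rho=|\bu\rangle\langle\bu|$. We obtain $\inner{u,(A+\varepsilon)^{-1}u}\leq k$. The vectors $v_\varepsilon=T^*(A+\varepsilon)^{-1}u$ then satisfy $\|v_\varepsilon\|^2\leq k$ and $\|u-Tv_\varepsilon\|^2\leq k\varepsilon$. Any weak limit point is a solution.
\end{proof}

We fix this $T$, and an admissible sequence $(T_i)$ with limit $T$. Let $P$ be the support projection of $T$. The range of $T$ contains the columns of $a$ and their translates, so Corollary \ref{syzygy} shows that $\tau(P)=d$. Since $Pv$ is the shortest vector with image $Tv$, we have
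\begin{equation}\label{division}
\|Pv\|^2\leq k\|\bu\|^2\qquad\textrm{whenever }\bu\in\RR\textrm{ and }Tv=\iota\bu .
\end{equation}

\begin{lemma}\label{tail}
Let $f\in\Lip$, and let $E$ be separated from $\supp f$. If $\bu\in\RR$ and $v\in\ell^2$ satisfy $Tv=\iota\bu$, then
\[
\Big(\sum_{x\in E\cap S_n}\|Pf\lambda_xv\|^2\Big)^{1/2}\leq C\big([v]^{t/2}_n+e^{-tn/2}\|\bu\|\big).
\]
\end{lemma}
\begin{proof}
By scaling we may assume that $\|\bu\|=1$; if $\bu=0$, omit the extra column in what follows. Let $B_i$ be obtained from $T_i$ by adjoining a good representative of $\bu$ as an extra column, with basis vector $\delta_0$. Then $\eta=v-\delta_0$ and its translates lie in the kernel of the limit $B$.

By Corollary \ref{syzygy}, the class $\bw_x$ of $([B_i,f]\lambda_x\eta)$ lies in $\RR$. For $x\in E$ we have $f(x)=0$, so $\iota\bw_x=Bf\lambda_x\eta=Tf\lambda_xv$. Thus $\|Pf\lambda_xv\|^2\leq k\|\bw_x\|^2$ by \eqref{division}. Now apply Lemma \ref{commutator}(2) to each $B_i$.
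\end{proof}

\subsection{Division with Exponential Decay}

Our goal is to solve $Tv=\iota\bu$ with $v$ decaying exponentially. We first count cuts, as in \cite{BMM}, in order to replace $P$ by a finite matrix.

\begin{lemma}\label{rapid}
There are $n_0\in\nn$, $t_1\in(0,t]$ and an equivariant projection $P'$, with range in $\ell^2(G,\cc^{n_0})$, such that $|P'|_{t_1}<\infty$ and $\|P-P'\|\leq\frac14$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{tail} to $v=P\delta_j$ and $\bu=\bu^j$, and sum the squares over $j$. By Minkowski's inequality, both $\|Pf_\nu P\chi_{E_\nu}\chi_n\|_{\HS}$ and $\|P(1-f_\nu)P\chi_{E'_\nu}\chi_n\|_{\HS}$ are at most
\[
y_n=C\Big(e^{-tn/2}+\sum_je^{-t|j-n|/2}[P]_j\Big).
\]
We have the identity
\[
\chi_{E'_\nu}P\chi_{E_\nu}=\chi_{E'_\nu}Pf_\nu P\chi_{E_\nu}+\big(\chi_{E_\nu}P(1-f_\nu)P\chi_{E'_\nu}\big)^* .
\]
Together with Lemma \ref{cuts} it gives $[P]_{n+m}^2\leq\gamma_{n,m}+\gamma'_{n,m}$ for $m\geq1$, where the non-negative numbers on the right satisfy $\sum_m\gamma_{n,m}\leq Cy_n^2$ and $\sum_n\gamma'_{n,m}\leq Cy_m^2$.

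Multiply by $(1+n+m)^N$, and sum over the pairs with $m\geq1$ and $n/2\leq m\leq2n$. For large $j$ at least $j/4$ of these pairs have $n+m=j$. Hence
\[
\sum_j(1+j)^{N+1}[P]_j^2\leq C+C\sum_n(1+n)^Ny_n^2\leq C+C\sum_j(1+j)^N[P]_j^2 .
\]
The last sum is finite for $N=0$, so by induction it is finite for all $N$. In particular $\sum_j(1+j)[P]_j<\infty$.

The blocks of $P$ are Hilbert--Schmidt, so \eqref{rd} now shows that $P$ is a norm limit of finite matrices over $\cc[G]$. Choose such a matrix $h=h^*$, of size $n_0$, with $\|h-P\|\leq\frac18$. Let $P'$ be its spectral projection for $(\frac12,\infty)$. The spectrum of $h$ lies in $[-\frac18,\frac18]\cup[\frac78,\frac98]$, so $\|P-P'\|\leq\frac14$.

On these two intervals the indicator function of $(\frac12,\infty)$ is approximated by polynomials of degree $n$ with an error exponentially small in $n$. Each column of $P'$ is therefore exponentially close to a vector supported in a ball of radius $Cn$. Thus $|P'|_{t_1}<\infty$ for small $t_1>0$.
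\end{proof}

As $P$ and $P'$ are close, $\tau(P')=d$, and $P$ restricts to an isomorphism from $P'\ell^2$ onto $P\ell^2$ whose inverse has norm at most $2$. So $T$ is injective on $P'\ell^2$, and there are unique bounded linear maps
\[
V:\RR\to P'\ell^2,\quad \Pi:\ell^2\to P'\ell^2\qquad\textrm{with}\qquad TV=\iota,\quad T\Pi=T .
\]
The operator $\Pi$ is equivariant, is the identity on $P'\ell^2$, and has columns $V\bu^j$.

\begin{thm}\label{exponential}
There is $s\in(0,t_1]$ such that $V$ is bounded from $\RR$ to $\ell^2_s$. In particular $|\Pi|_s<\infty$.
\end{thm}
\begin{proof}
Let $v=V\bu$ with $\|\bu\|=1$. Since $P'v=v$, we have $P'f_\nu\lambda_xv=f_\nu\lambda_xv+[P',f_\nu]\lambda_xv$. Applying $P$ to this vector at most halves its norm, and therefore
\[
\|f_\nu\lambda_xv\|\leq2\|Pf_\nu\lambda_xv\|+3\|[P',f_\nu]\lambda_xv\| .
\]
Put $c=t_1/2$. Lemmas \ref{cuts}, \ref{tail} and \ref{commutator}(2) give
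\[
\sum_{j>n}[v]_j^2\leq\sum_\nu\sum_{x\in E_\nu\cap S_n}\|f_\nu\lambda_xv\|^2\leq C\big([v]_n^c+e^{-cn}\big)^2 .
\]
For $0<s\leq c/2$ and $R\in\nn$ put $w_n=e^{s\min(n,R)}$. Multiply by $w_n^2$ and sum over $n$. By Young's inequality,
\[
\sum_j\Big(\sum_{n<j}w_n^2\Big)[v]_j^2\leq C_1\Big(1+\sum_jw_j^2[v]_j^2\Big),
\]
where $C_1$ is independent of $s$, $R$ and $\bu$, and the right hand side is finite.

Fix an integer $L\geq4C_1$, and then $s$ with $e^{2sL}\leq2$. For $j\geq L$ the inner sum on the left is at least $2C_1w_j^2$. We conclude that $\sum_{j\geq L}w_j^2[v]_j^2\leq1+2\|v\|^2$. Letting $R\to\infty$ proves the theorem.
\end{proof}

\section{Null Vectors of Slow Growth}\label{null}

\subsection{Cutting a Null Vector}

Put $r=s/4$. The operators $T$, $P'$ and $\Pi$ are bounded on $\ell^2_{-r}$, the identities between them hold there by density, and $T_i\to T$ as operators on $\ell^2_{-r}$. For $f\in\Lip$ and $\xi\in\ell^2_{-r}$ let $\partial_f\xi\in\HH$ be the class of $([T_i,f]\xi)$. Then $\iota\partial_f\xi=[T,f]\xi$.

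\begin{definition}
We let $\NN$ be the space of those $\xi\in\ell^2_{-r}(G,\cc^{n_0})$ for which
\[
P'\xi=\xi,\qquad T\xi=0,\qquad\partial_f\xi\in\RR\ \textrm{ for all }f\in\Lip .
\]
\end{definition}

This is a closed, translation invariant subspace, and we regard it as a Hilbert space with the norm $\|\cdot\|_{-r}$. Since $T$ is injective on $P'\ell^2$, we have $\NN\cap\ell^2=0$.

\begin{lemma}\label{existence}
There is $\xi\in\NN$ with $\xi(1)\neq0$ and $[\xi]_n\leq C(1+n)$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{smallrank} to $B_i=T_iP'$. The projections $e_i=P'-p_i$ have trace at least $m_i/2$, and $\|T_ie_i\|$ is negligible. For some $j\leq n_0$ we have $\inner{\delta_j,e_i\delta_j}\geq\tau(e_i)/n_0$ for almost all $i$. Put $\xi_i=e_i\delta_j/\tau(e_i)$.

By Lemma \ref{growth}, $[\xi_i]_n\leq C(1+n)$ uniformly in $i$. So the $\xi_i$ converge in $\ell^2_{-r}$ to a vector $\xi$ with the same bound, and $\xi(1)\neq0$. Clearly $P'\xi=\xi$. Finally $\|\xi_i\|\leq2/m_i$ and $\|T_i\xi_i\|$ is negligible. Hence $T\xi=0$, and $\partial_f\xi\in\RR$ by Lemma \ref{cutting}.
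\end{proof}

Multiplying an element of $\NN$ by a function destroys the equation $T\xi=0$. The next lemma repairs it by an exponentially decaying correction.

\begin{lemma}\label{module}
For $f\in\Lip$ and $\xi\in\NN$ there is a unique $\pi(f)\xi\in\NN$ with $\pi(f)\xi-f\xi\in\ell^2$. It is given by
\[
\pi(f)\xi=f\xi+K_f\xi,\qquad K_f=[\Pi,f]-V\partial_f ,
\]
and has the following properties.
\begin{enumerate}
\item The map $K_f:\NN\to\ell^2_s$ is compact, of norm at most $C\|f\|_{\Lip}$.
\item The map $\pi$ is a unital algebra homomorphism which vanishes on finitely supported functions, and $\lambda_x\pi(f)=\pi(f^x)\lambda_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{commutator}(1) to $\Pi$ with exponent $s$, and to the $T_i$ with exponent $t$. It bounds $[\Pi,f]$ and $\partial_f$ on $\ell^2_{-r}(G,\cc^{n_0})$, and shows that they are norm limits of their restrictions to balls. These restrictions have finite rank. With Theorem \ref{exponential} this proves (1).

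Put $w=K_f\xi$ and $\xi'=f\xi+w=\Pi f\xi-V\partial_f\xi$. Then $P'\xi'=\xi'$ and $T\xi'=Tf\xi-[T,f]\xi=0$. To see that $\xi'\in\NN$, let $g\in\Lip$ and write
\begin{equation}\label{leibniz}
[T_i,g]\xi'=[T_i,gf]\xi+\big([T_i,g]w-g[T_i,f]\xi\big).
\end{equation}
The first term represents $\partial_{gf}\xi\in\RR$. For the second, let $(u_i)$ be a good representative of $\partial_f\xi$. Adjoin it to $T_i$ as an extra column, with basis vector $\delta_0$, to obtain $B_i$. As $Tw=-\iota\partial_f\xi$, the square summable vector $w+\delta_0$ lies in the kernel of the limit. By Corollary \ref{syzygy},
\[
[B_i,g](w+\delta_0)=[T_i,g]w-gu_i+g(1)u_i
\]
represents an element of $\RR$. Subtracting $g(1)\partial_f\xi$ shows that the second term of \eqref{leibniz} does too. So $\xi'\in\NN$.

Uniqueness holds because $\NN\cap\ell^2=0$, and every assertion in (2) follows from uniqueness.
\end{proof}

\subsection{The Vanishing Theorem}

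We will cut a null vector into pieces indexed by a large sphere, and add up the values of the pieces at the identity. Each value is exponentially small, but the number of pieces may grow at a larger exponential rate. To sum them we need a Hilbert--Schmidt estimate for the finite rank operators
\[
Y_{\nu,n}=\chi_{E_\nu}\chi_n\pi(f_\nu):\NN\to\ell^2(G,\cc^{n_0}).
\]
As $f_\nu$ vanishes on $E_\nu$, Lemma \ref{module}(1) gives $\|Y_{\nu,n}\|\leq Ce^{-sn}$. We improve this by a compactness argument of the kind used for transfer operators, \cite{Hen}.

\begin{lemma}\label{hilbertschmidt}
The numbers $\theta_n=\big(\sum_\nu\|Y_{\nu,n}\|_{\HS}^2\big)^{1/2}$ tend to zero exponentially fast.
\end{lemma}
\begin{proof}
We use the shadows $\Sh(w)$ of Lemma \ref{shadows}. Fix a large integer $L$. Let $W_\nu$ be the set of $w\in S_L$ such that $w^{-1}$ lies on a geodesic from $1$ to a point of $E_\nu$. Define
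\[
\Lambda_\nu:\bigoplus_{w\in W_\nu}\NN\to\NN,\qquad(\xi_w)\mapsto\sum_w\lambda_w\pi(f_\nu)\xi_w .
\]
By Lemma \ref{module}(1), as a map into $\ell^2_{-r}$ this is a compact perturbation of $(\xi_w)\mapsto\sum_w\lambda_wf_\nu\xi_w$. By Lemma \ref{shadows}, the vector $\lambda_wf_\nu\xi_w$ is supported in $\Sh(w)$ and has norm at most $Ce^{-rL}\|\xi_w\|_{-r}$ in $\ell^2_{-r}$. The shadows have bounded overlap. Composing with the orthogonal projection onto $\NN$, we can therefore write
\begin{equation}\label{essential}
\Lambda_\nu=\Lambda_\nu'+\Lambda_\nu'',\qquad\|\Lambda_\nu'\|\leq Ce^{-rL},\qquad\Lambda_\nu''\textrm{ of finite rank},
\end{equation}
with $C$ independent of $L$.

Let $x\in E_\nu\cap S_{n+L}$. Choose $w\in W_\nu$ with $w^{-1}$ on a geodesic from $1$ to $x$, and put $x'=wx$. Then $|x'|=n$ and $\dist(x',w)=n+L$, so $(x'|w)=0$. By Lemma \ref{cuts} there is an index $\mu$ with $x'\in E_\mu$ and $w\in E'_\mu$. For large $L$, Lemma \ref{shadows}(3) shows that $f_\mu=1$ on $\Sh(w)$, which contains the support of $f_\nu^w$. Hence $\lambda_w\pi(f_\nu)=\pi(f_\mu)\lambda_w\pi(f_\nu)$ by Lemma \ref{module}(2), and for all $\xi\in\NN$
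\[
\big(\pi(f_\nu)\xi\big)(x)=\big(\lambda_w\pi(f_\nu)\xi\big)(x')=\big(Y_{\mu,n}\lambda_w\pi(f_\nu)\xi\big)(x') .
\]
The pair $(w,x')$ determines $x$. Summing over $x$ and over an orthonormal basis of $\NN$ gives
\[
\|Y_{\nu,n+L}\|_{\HS}^2\leq\sum_\mu\|Y_{\mu,n}\Lambda_\nu\|_{\HS}^2 .
\]
By \eqref{essential},
\[
\|Y_{\mu,n}\Lambda_\nu\|_{\HS}\leq Ce^{-rL}\|Y_{\mu,n}\|_{\HS}+\|Y_{\mu,n}\|\,\|\Lambda_\nu''\|_{\HS}.
\]
For a sufficiently large fixed $L$ we obtain $\theta_{n+L}\leq\frac12\theta_n+Ce^{-sn}$ for all $n$, and the lemma follows.
\end{proof}

\begin{thm}\label{vanishing}
If $\xi\in\NN$ satisfies $[\xi]_n\leq C(1+n)$, then $\xi(1)=0$.
\end{thm}
\begin{proof}
For $n\geq1$ take the functions $g_{\nu,x}$ of Lemma \ref{partition}. By that lemma and Lemma \ref{module}(2),
\[
\xi=\sum_\nu\sum_{x\in E_\nu\cap S_n}\lambda_x^{-1}\pi(f_\nu)\pi(g_{\nu,x})\pi(f_\nu)\lambda_x\xi .
\]
Evaluate at the identity, noting that $(\lambda_x^{-1}\zeta)(1)=\zeta(x)$. The operators $\pi(g_{\nu,x})$ are uniformly bounded, so the Cauchy--Schwarz inequality gives
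\[
\|\xi(1)\|\leq C\theta_n\Big(\sum_\nu\sum_{x\in E_\nu\cap S_n}\|\pi(f_\nu)\lambda_x\xi\|_{-r}^2\Big)^{1/2}.
\]

We claim that the last factor is at most $C(1+n)$. Write $\pi(f_\nu)=f_\nu+[\Pi,f_\nu]-V\partial_{f_\nu}$. As in \eqref{far}, the first term contributes at most
\[
C\sum_me^{-rm}\sum_{|j-n|\leq m}[\xi]_j\leq C(1+n).
\]
By Lemma \ref{commutator}(2), applied to $\Pi$ and to the $T_i$, the other two contribute at most $C[\xi]_n^{s/2}\leq C(1+n)$. Thus $\|\xi(1)\|\leq C(1+n)\theta_n$, which tends to zero by Lemma \ref{hilbertschmidt}.
\end{proof}

Lemma \ref{existence} and Theorem \ref{vanishing} contradict each other, and so we have proved the following.

\begin{thm}\label{nodegeneration}
There is no degeneration over a word hyperbolic group.
\end{thm}

\section{Spectral Density and Determinants}\label{determinants}

\subsection{The Uniform Estimate}

For an equivariant operator $b:\ell^2(G,\cc^l)\to\ell^2(G,\cc^k)$ and $\varepsilon\geq0$, let $F_b(\varepsilon)$ be the trace of the spectral projection of $(b^*b)^{1/2}$ for $[0,\varepsilon]$. Equivalently, $F_b(\varepsilon)$ is the largest von Neumann dimension of a closed invariant subspace on which $b$ has norm at most $\varepsilon$, \cite[Chapter 2]{L1}. Hence
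\begin{equation}\label{shift}
F_b(\varepsilon)\leq F_{b'}(\varepsilon+\|b-b'\|).
\end{equation}

With Theorem \ref{nodegeneration} available we come to the main theorem of the paper.

\begin{thm}\label{main}
Let $G$ be a word hyperbolic group, let $t,M>0$, and let $a\in\BB(t,M)$. There are $C,\alpha>0$ and a neighbourhood $U$ of $a$ in $\BB(t,M)$, for the operator norm, such that
\[
F_b(\varepsilon)\leq F_a(0)+C\varepsilon^\alpha\qquad\textrm{for all }b\in U\textrm{ and }\varepsilon\geq0 .
\]
\end{thm}
\begin{proof}
Decreasing $t$ enlarges $\BB(t,M)$, so we may assume that $2t\leq\kappa$. If the statement fails, there are $b_i\in\BB(t,M)$ and $\varepsilon_i\geq0$ with $\|b_i-a\|\leq1/i$ and
\[
m_i:=F_{b_i}(\varepsilon_i)-F_a(0)>i\,\varepsilon_i^{1/i}.
\]
Then $0<m_i\leq l$ and $\varepsilon_i\leq(m_i/i)^i$, so $\varepsilon_i\to0$. By \eqref{shift} and right continuity of $F_a$ we get $m_i\to0$. After discarding finitely many terms, $m_i\leq1$.

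Let $q_i$ be the spectral projection of $(b_ib_i^*)^{1/2}$ for $[0,\varepsilon_i]$. The rank of $a$ is $d=l-F_a(0)$, and
\[
\tau(q_i)=k-l+F_{b_i}(\varepsilon_i)=k-d+m_i,\qquad|q_ib_i|_0\leq\sqrt k\,\varepsilon_i\leq\sqrt k\,m_i^i .
\]
This is a degeneration, contrary to Theorem \ref{nodegeneration}.
\end{proof}

\subsection{Continuity of the Determinant}

\begin{definition}[\cite{FK,L1}]
The \emph{Fuglede--Kadison determinant} of $b$ is
\[
\det b=\exp\int_{(0,\infty)}\log\varepsilon\;dF_b(\varepsilon)\in[0,\infty).
\]
For $k=l$, the \emph{regular determinant} $\detr b$ equals $\det b$ if $b$ is injective, and is zero otherwise.
\end{definition}

By monotone convergence $\detr b=\inf_{\varepsilon>0}\exp\big(\frac12\tau(\log(b^*b+\varepsilon))\big)$. So the regular determinant is upper semicontinuous over every group.

\begin{thm}\label{continuity}
Let $G$ be a word hyperbolic group and let $t,M>0$.
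\begin{enumerate}
\item On the set of operators in $\BB(t,M)$ of any given rank, $\log\det$ is finite and locally H\"older continuous.
\item If $k=l$, the injective operators form an open subset of $\BB(t,M)$, and $\detr$ is continuous on all of $\BB(t,M)$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $a$, $U$ and $\alpha$ as in Theorem \ref{main}, and let $R\geq1$ bound the operator norms on $\BB(t,M)$. Let $b,b'\in U$ have the same rank $d$ as $a$. Integration by parts gives
\[
\log\det b=d\log R-I(b),\qquad I(b)=\int_0^R\big(F_b(\varepsilon)-F_a(0)\big)\frac{d\varepsilon}{\varepsilon},
\]
and $0\leq I(b)\leq C$ by Theorem \ref{main}.

Suppose that $\eta=\|b-b'\|\leq1$. The interval $(0,\sqrt\eta]$ contributes at most $C\eta^{\alpha/2}$ to $I(b)$. For $\varepsilon\geq\sqrt\eta$ we use \eqref{shift} and the inequality $1/\varepsilon\leq(1+\sqrt\eta)/(\varepsilon+\eta)$. This yields
\[
I(b)\leq C\eta^{\alpha/2}+(1+\sqrt\eta)\big(I(b')+d\eta\big).
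\]
Exchanging $b$ and $b'$ proves (1).

If $a$ is injective, Theorem \ref{main} with $\varepsilon=0$ shows that every $b\in U$ is injective. So $\detr$ is continuous at $a$ by (1). If $a$ is not injective then $\detr a=0$, and continuity at $a$ follows from upper semicontinuity.
\end{proof}

We can now answer L\"uck's question for the groups named in the abstract.

\begin{corollary}\label{luck}
Suppose that $\Gamma$ has a subgroup of finite index which embeds in $\zz^n\times G$, where $n\geq0$ and $G$ is word hyperbolic. For every finite set $\Sigma\subseteq\Gamma$ and every $k$, the regular Fuglede--Kadison determinant is continuous on the space of matrices in $M_k(\cc[\Gamma])$ supported in $\Sigma$.
\end{corollary}
\begin{proof}
Restriction to a subgroup of finite index raises $\detr$ to a fixed power, and induction to a larger group preserves it, \cite[Theorem 3.14]{L1}. Both operations take matrices of fixed finite support linearly to matrices of fixed finite support. So we may assume that $\Gamma=\zz^n\times G$. The case $n=0$ is contained in Theorem \ref{continuity}(2).

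For $n>0$, view a matrix $b$ as a Laurent polynomial $b(z)$ with values in $M_k(\cc[G])$, and put $u_b(z)=\log\detr b(z)$. The logarithm of the regular determinant of a holomorphic family is plurisubharmonic or identically $-\infty$, \cite{Br}. By Fourier transform, $\log\detr b$ is the mean of $u_b$ over the unit torus.

Let $b_i\to a$ be an ordinary convergent sequence. By upper semicontinuity we may assume that $\detr a>0$. The functions $u_{b_i}$ are locally uniformly bounded above on $(\cc\setminus\{0\})^n$. By the case $n=0$ they converge pointwise to $u_a$, which is not identically $-\infty$. Such a sequence of subharmonic functions is, after discarding finitely many terms, relatively compact in $L^1_{\mathrm{loc}}$, \cite[Theorem 3.2.12]{Hor}. So it converges to $u_a$ in $L^1_{\mathrm{loc}}$.

The means of $u_{b_i}$ and $u_a$ over the tori $\{|z_j|=e^{x_j}\}$ are finite convex functions of $x\in\rr^n$. These means converge in $L^1_{\mathrm{loc}}$, hence pointwise by convexity. Take $x=0$.
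\end{proof}

The Brown measure of a square matrix $b$ is the probability measure $\frac1{2\pi k}\Delta_z\log\detr(b-z)$, which is supported in the spectrum of $b$, \cite{Br}.

\begin{corollary}
Over a word hyperbolic group, the Brown measure is a weakly continuous function of the square matrix $b\in\BB(t,M)$.
\end{corollary}
\begin{proof}
If $b_i\to a$, the subharmonic functions $\log\detr(b_i-z)$ converge pointwise to $\log\detr(a-z)$ by Theorem \ref{continuity}(2). As in the previous proof they converge in $L^1_{\mathrm{loc}}$, and so their Laplacians converge. All the measures are supported in one disc.
\end{proof}

Finally let $X$ be a finite free $G$-CW complex with a chosen cellular basis, and let $\rho:G\to GL_m(\cc)$ be a representation. Replacing each group element $g$ by $\rho(g)\otimes g$ in the boundary matrices gives the twisted $L^2$-chain complex of \cite{L2}, with differentials $c_p^\rho$. Its $L^2$-torsion is $-\sum_p(-1)^p\log\det c_p^\rho$.

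\begin{corollary}
Let $G$ be word hyperbolic. The twisted $L^2$-torsion of $X$ is finite for every $\rho$. It is locally H\"older continuous on each subset of $\mathrm{Hom}(G,GL_m(\cc))$ on which the twisted $L^2$-Betti numbers are constant. The set on which these numbers all vanish is open.
\end{corollary}
\begin{proof}
The matrices $c^\rho_p$ have fixed finite support and are locally Lipschitz in $\rho$. The Betti numbers determine their ranks, so Theorem \ref{continuity}(1) applies. By Theorem \ref{main} with $\varepsilon=0$, a small change of $\rho$ decreases no rank, and hence increases no Betti number.
\end{proof}

\begin{remark}
The common exponential bound cannot be dropped, even for $G=\zz$. On the unit circle $1-z$ is a uniform limit of continuous functions which vanish on an arc. By upper semicontinuity it is therefore a uniform limit of Laurent polynomials whose regular determinants tend to zero, while $\detr(1-z)=1$. The polynomials $2^{-n}(1-z)^n$ show that the exponent $\alpha$ must be allowed to depend on $a$.
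\end{remark}

\section{Appendix on Hyperbolic Geometry}

This appendix contains the geometric statements used above. The Gromov product at $w$ is
\[
(x|y)_w=\tfrac12\big(\dist(w,x)+\dist(w,y)-\dist(x,y)\big),
\]
and we fix $\delta\geq0$ such that $(x|y)_w\geq\min\{(x|z)_w,(z|y)_w\}-\delta$ for all $w,x,y,z\in G$.

\begin{thm}[\cite{dlH,Jol}, {\cite[Lemma 3.1]{BMM}}]\label{haagerup}
There is a constant $C$ such that, for every function $\beta$ supported on $S_m$ and every $\eta\in\ell^2(G)$, both $\|\beta*\eta\|$ and $\|\eta*\beta\|$ are at most $C(1+m)\|\beta\|\,\|\eta\|$.
\end{thm}

The next two lemmas are versions of \cite[Lemmas 3.3 and 3.2]{BMM}.

\begin{lemma}\label{counting}
Let $E$ and $Z$ be separated. There is a constant $C$ such that, for all $n$ and all functions $\beta$ on $G$,
\[
\sum_{x\in E\cap S_n}\sum_{z\in Z}|\beta(x^{-1}z)|^2\leq C\|\beta\|^2 .
\]
\end{lemma}
\begin{proof}
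The Gromov products on $E\times Z$ are bounded by some $D'$. If $x^{-1}z=g$, then $(x^{-1}|g)=n-(x|z)\geq n-D'$. So two pairs giving the same $g$ satisfy $\dist(x_1^{-1},x_2^{-1})\leq2D'+2\delta$. Each $g$ therefore occurs a bounded number of times.
\end{proof}

\begin{lemma}\label{cuts}
If $x\neq z$ and $(x|z)=0$, there is $\nu$ with $x\in E_\nu$ and $z\in E'_\nu$. Consequently, for every $\xi:G\to H$, $n\geq0$ and $m\geq1$,
\[
[\xi]_{n+m}^2\leq\sum_\nu\sum_{x\in E_\nu\cap S_n}\|\chi_{E_\nu'}\chi_m\lambda_x\xi\|^2 .
\]
\end{lemma}
\begin{proof}
Choose $\nu$ with $z\in E'_\nu$. As $\sigma(x,z)\geq\frac12$, we have $x\in E_\nu$. Given $g\in S_{n+m}$, let $x^{-1}\in S_n$ lie on a geodesic from $1$ to $g$, and put $z=xg$. Then $|z|=m$, $x\neq z$, $(x|z)=0$ and $(\lambda_x\xi)(z)=\xi(g)$. The pair $(x,z)$ determines $g$.
\end{proof}

Let $D$ bound the Gromov products on all the sets $E_\nu\times\supp f_\nu$. The \emph{shadow} of $w\in G$ is
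\[
\Sh(w)=\{z:(z|w)\geq|w|-D\}=\{z:(z|1)_w\leq D\}.
\]

\begin{lemma}\label{shadows}
Shadows have the following properties.
\begin{enumerate}
\item Suppose that $w^{-1}$ lies on a geodesic from $1$ to $x\in E_\nu$. For $z\in\supp f_\nu$ we have $wz\in\Sh(w)$ and $|wz|\geq|w|+|z|-2D$.
\item The number of $w\in S_n$ whose shadow contains a given point is bounded, independently of $n$ and of the point.
\item If $|w|$ is large enough, then $\sigma(z,w)\leq\frac1{16}$ for all $z\in\Sh(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) we have $(w^{-1}|z)\leq(x|z)\leq D$, while
\[
|wz|=|w|+|z|-2(w^{-1}|z),\qquad(wz|w)=|w|-(w^{-1}|z).
\]
If the shadows of $w,w'\in S_n$ meet, then $(w|w')\geq n-D-\delta$. Thus $\dist(w,w')\leq2D+2\delta$, which gives (2). For (3) note that $\sigma(z,w)\leq e^{-\kappa(|w|-D)}$.
\end{proof}

\begin{lemma}\label{partition}
For each $n\geq1$ there are functions $g_{\nu,x}\in\Lip$, indexed by $\nu$ and $x\in E_\nu\cap S_n$, such that $\|g_{\nu,x}\|_{\Lip}\leq C$ independently of $n$, $\nu$ and $x$, and
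\[
\sum_\nu\sum_{x\in E_\nu\cap S_n}(f_\nu\,g_{\nu,x}\,f_\nu)(xz)=1\qquad\textrm{whenever }|z|>n .
\]
\end{lemma}
\begin{proof}
Put
\[
h(z)=\max\Big\{1,\ \sum_\nu\sum_{x\in E_\nu\cap S_n}f_\nu(xz)^3\Big\},\qquad g_{\nu,x}(xz)=\frac{f_\nu(xz)}{h(z)} .
\]
If $|z|>n$, the proof of Lemma \ref{cuts} shows that some term of the double sum equals $1$. The required identity follows.

Let $w=x^{-1}$ and $\varphi(z)=g_{\nu,x}(xz)$. Then $0\leq\varphi\leq1$, and $\varphi$ is supported in $\Sh(w)$ by Lemma \ref{shadows}(1). It remains to show that
\[
|\varphi(z)-\varphi(z')|\leq Ce^{-\kappa(z|z')_w}.
\]
We may assume that $z\in\Sh(w)$ and $(z|z')_w>D+\delta$. Hyperbolicity at $w$ then gives $(z'|1)_w\leq D+\delta$. So $(z|w)$ and $(z'|w)$ are both at least $n-D-\delta$.

Consider a term of the double sum, indexed by $\nu'$ and $x'$, which is non-zero at $z$ or at $z'$. The shadow of $w'=x'^{-1}$ contains that point, so $(w|w')\geq n-D-2\delta$ and $\dist(w,w')\leq2D+4\delta$. There are boundedly many such terms, and each of them changes between $z$ and $z'$ by at most
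\[
Ce^{-\kappa(z|z')_{w'}}\leq Ce^{-\kappa(z|z')_w}.
\]
The same bound therefore holds for $|h(z)-h(z')|$. It also holds for $|f_\nu(xz)-f_\nu(xz')|$, and $h\geq1$, so the estimate for $\varphi$ follows.
\end{proof}

\end{document}
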